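\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sff}{\mathrm{I\!I}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\title[Multiplicity one by a single blow-up]{Multiplicity one for the Allen--Cahn equation by a single blow-up}
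\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chodosh and Mantoulidis proved that if Allen--Cahn solutions on a $3$-manifold, with bounded energy and Morse index, converge with multiplicity to a minimal surface, then that surface or its two-sided double cover has a positive Jacobi field. We give a short proof, valid for smooth limits in every dimension $n\geq3$. It needs no Toda system, no pointwise curvature estimate, no classification of stable solutions in $\RR^n$, and no gluing construction of barriers. Stability makes the mean curvature of the level sets $O(\eps)$ in $L^1$, while the layers are much more than $\eps$ apart. One blow-up about a best-fitting hypersurface then produces the Jacobi field. The same blow-up leads to a short proof of their upper semicontinuity theorem for the index.
\end{abstract}

\maketitle

\section{Introduction}

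Min-max methods produce minimal hypersurfaces with integer multiplicities, so different min-max problems may return the same hypersurface. Marques--Neves \cite{MN} conjectured that for generic metrics the two-sided unstable components have multiplicity one. Guaraco \cite{Gua} and Gaspar--Guaraco \cite{GG} developed a min-max theory based on the limit $\eps\to0$ in the Allen--Cahn equation
\begin{equation}\label{eq:ac}
\eps^2\Delta u=W'(u).
\end{equation}
In this setting Chodosh--Mantoulidis \cite{CM} proved a strong form of the conjecture in dimension three. Their proof has four stages.
\begin{enumerate}
\item The classification of Ambrosio--Cabr\'e \cite{AC} describes stable solutions at scale $\eps$.
\item The reduction of Wang--Wei \cite{WW1} gives an approximate Toda system for the sheets of $\{u=0\}$.
\item A bootstrap on this system gives pointwise curvature and separation estimates, and hence a Jacobi field away from the points where the index concentrates.
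\item Barriers, built by a gluing argument, bound the Jacobi field near those points.
\end{enumerate}
Wang--Wei \cite{WW2} extended their second order estimates to higher dimensions, and Florit-Simon--Serra \cite{FSS} supplied (1) in dimension four. Liu--Luo--Wang--Wei--Wei--Wu \cite{L2} proved a sheeting theorem which gives (1) up to dimension seven, and deduced multiplicity one using the estimates of \cite{WW2} and the barriers of \cite{CM}. Strictly stable limits were treated, also by barriers, by Guaraco--Marques--Neves \cite{GMN}.

In this paper we give a proof that omits all four stages.

\subsection{Notation}

As in \cite{CM}, the potential $W\in C^\infty(\RR)$ is even, nonnegative, and zero exactly at $\pm1$, with $W''(\pm1)=2$, $W''(0)<0$, and $tW'(t)<0$ for $0<|t|<1$. The function $q=\sqrt{2W}$ is smooth on $[-1,1]$, and
\[
W'=qq',\qquad W''=(q')^2+qq'',\qquad q'(\pm1)=\mp\sqrt2 .
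\]
The heteroclinic solution $\HH$ is defined by $\HH'=q(\HH)$, $\HH(0)=0$. Its energy is $\sigma=\int_{-1}^1q$.

All solutions of \eqref{eq:ac} take values in $[-1,1]$. Their energy density and discrepancy are
\[
e=\frac{W(u)}\eps+\frac\eps2|\nabla u|^2,\qquad \xi=\frac{W(u)}\eps-\frac\eps2|\nabla u|^2,
\]
and $\xi^-=\max\{-\xi,0\}$. Stability, index and nullity refer to the form
\[
Q(\psi)=\int\eps|\nabla\psi|^2+\eps^{-1}W''(u)\psi^2
\]
on compactly supported functions. Where $\nabla u\neq0$, the level set of $u$ has normal $\nu=\nabla u/|\nabla u|$, second fundamental form $\sff$, and mean curvature $H=\divg\nu$. The varifold $V[u]$ has weight $\sigma^{-1}\eps|\nabla u|^2\,d\vol$ and tangent planes $\nu^\perp$.

We quote the following compactness theory, which predates \cite{CM}.

\begin{theo}\label{theo:background}
Let $u_i$ solve \eqref{eq:ac} on $(M^n,g)$ with $\eps_i\to0$ and bounded energy. Along a subsequence, the following hold in the interior of $M$.
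\begin{enumerate}
\item[(a)] \textup{(\cite[Theorem 1, Proposition 3.4]{HT}, \cite[Appendix B]{Gua}.)} The $V[u_i]$ converge to a stationary integral varifold $V$, $e\,d\vol\rightharpoonup\sigma\|V\|$, and $|u_i|\to1$ locally uniformly off $\spt\|V\|$. Moreover $\int_{B_s(x)}e\leq Cs^{n-1}$, locally uniformly in $x$.
\item[(b)] \textup{(\cite{TW,Wic,Gua}.)} If $3\leq n\leq7$ and $\ind(u_i)$ is bounded, then $\spt\|V\|$ is a smooth embedded minimal hypersurface.
\end{enumerate}
\end{theo}

\subsection{Main results}

\subsubsection{Multiplicity}

\begin{theo}\label{theo:main}
Let $(M^n,g)$, $n\geq3$, be compact, possibly with boundary. Let $u_i$ and $V$ be as in Theorem \ref{theo:background}, with $\ind(u_i)\leq I_0$. Let $\Sigma\subset M\setminus\partial M$ be a closed, connected, smooth embedded hypersurface near which $\spt\|V\|=\Sigma$, and let $m$ be the (constant) multiplicity of $V$ on $\Sigma$. Then one of the following holds:
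\begin{enumerate}
\item $\Sigma$ is two-sided and $m=1$;
\item $\Sigma$ is two-sided, $m\geq2$, and $\Sigma$ is stable and has a smooth positive Jacobi field;
\item $\Sigma$ is one-sided, and its two-sided double cover is stable and has a smooth positive Jacobi field.
\end{enumerate}
In particular, (1) holds if $g$ is bumpy or has positive Ricci curvature.
\end{theo}

Here \emph{bumpy} means that no closed immersed minimal hypersurface has a nonzero Jacobi field. For $n=3$, Theorem \ref{theo:main} is the main theorem of \cite{CM} (Theorems 1.7 and 4.1 there). The second of those statements also records that $\spt\|V\|$ is smooth. That is Theorem \ref{theo:background}(b), which plays no part in the proof below.

The argument runs as follows. Among the nearby hypersurfaces whose mean curvature lies in the kernel of the Jacobi operator of $\Sigma$, we choose the one that best fits the energy of $u$. Let $\delta$ be the $L^2$ height of the energy over it. If $m\geq2$, then $\delta\gg\eps$ for a soft reason. Away from finitely many points, stability shows that a typical level set has $\int|H|=O(\eps)$, and that its steep part can be cut away at cost $o(\delta)$. So the heights of the $m$ layers, divided by $\delta$, converge to ordered solutions of the linearized equation. These lie in $W^{1,2}$, so the exceptional points are removable. They cannot all coincide, or a better fit would exist. The top one minus the bottom one is a positive Jacobi field.

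\subsubsection{Index}

The following complement is \cite[Theorem 1.9]{CM}. It is not needed for Theorem \ref{theo:main}.

\begin{theo}\label{theo:index}
Let $(M^n,g)$, $n\geq3$, be closed, and let $u_i$, $V$ be as in Theorem \ref{theo:background}. If $V$ is a smooth closed embedded hypersurface $\Sigma$ with multiplicity one, then
$\ind(u_i)+\nul(u_i)\leq\ind(\Sigma)+\nul(\Sigma)$ for all large $i$.
\end{theo}

We bypass, and do not reprove, the pointwise curvature and separation estimates of \cite{CM} and the resulting $C^{2,\theta}$ convergence of level sets.

\begin{rema}[Sources of the ideas]
The local ingredients have Euclidean precedents, and we claim no novelty for them. Lemma \ref{lemm:basic}(a) adapts Modica's inequality \cite{Mod}. We test stability with $|\nabla u|$ as in Sternberg--Zumbrun \cite{SZ}, with the horizontal gradient as in Tonegawa \cite{Ton}, and with $q(u)$ as in \cite[Lemma 2.1]{L1}. Gazoulis \cite[Corollary 5.4]{Gaz} proved an estimate $\int|H|=O(\eps)$ for the quartic potential in $\RR^n$.

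The closest work is \cite{L2}. Its Section 2 proves a weighted $O(\eps^2)$ discrepancy bound for general $W$ by the scheme used in Steps 1--4 of Proposition \ref{prop:H}. That paper also discards the steep region by horizontal stability, and uses strong compactness of vertical energy integrals and harmonic approximation of the layers (see also \cite{FSS}). There, these tools start an iteration that leads to a sheeting theorem. What we add is that one global application of them, about the right hypersurface, already proves Theorem \ref{theo:main}.

The blow-up is modeled on Schoen--Simon \cite{SS}. The reference hypersurfaces come from the usual finite-dimensional reduction for minimal surfaces (cf.\ \cite{Whi}), and play the role of Almgren's center manifold.
\end{rema}

\subsection{Organization of the paper}

Section \ref{sec:heights} sets up the blow-up and does not use stability. Section \ref{sec:stable} proves two integral estimates for stable solutions. Section \ref{sec:bounded} completes the proof of Theorem \ref{theo:main}. Section \ref{sec:one} proves Theorem \ref{theo:index}, and Section \ref{sec:applications} recalls the consequence for min-max. Appendix \ref{app} contains a compactness lemma.

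\section{From phase transitions to height functions}\label{sec:heights}

\subsection{Setup}\label{subsec:setup}

Let $\Sigma$ be a closed, connected, two-sided minimal hypersurface with a compact tubular neighborhood $U$. Let $u_i$ be solutions defined near $U$ which satisfy the conclusions of Theorem \ref{theo:background}(a) with $V=m|\Sigma|$, $m\geq1$. We drop the index $i$ and pass to subsequences freely. Constants $c,C>0$ do not depend on $i$.

Fix $b\in(\frac12,1)$ such that $W''\geq1$ and $(W')^2\geq2W$ for $b\leq|t|\leq1$. The transition region $\cT=U\cap\{|u|\leq b\}$ lies within distance $o(1)$ of $\Sigma$. Off $\cT$ we have $\eps^2\Delta(1-|u|)\geq1-|u|$. The maximum principle and Schauder estimates therefore give the standard bounds
\begin{equation}\label{eq:decay}
1-|u|+\eps^k|\nabla^ku|\leq C_k\exp\big(-c\dist(\cdot,\cT)/\eps\big)\quad\text{on }U,\qquad k\geq1.
\end{equation}
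Thus boundary terms at a fixed distance from $\Sigma$ are $O(\exp(-c/\eps))$. We omit them when integrating by parts.

Let $J=\Delta_\Sigma+\kappa_\Sigma$, with $\kappa_\Sigma=|\sff_\Sigma|^2+\Ric(\nu_\Sigma,\nu_\Sigma)$, be the Jacobi operator, and let $\cK=\ker J$. The mean curvature of normal graphs over $\Sigma$ has linearization $-J$, which is invertible on $\cK^\perp$. So for $a$ in a small closed ball about $0\in\cK$, the implicit function theorem gives $v_a\in C^\infty(\Sigma)$ with $v_a-a\perp\cK$, whose normal graph $\Sigma_a$ has mean curvature $h_a\in\cK$. Both depend smoothly on $a$, and
\begin{equation}\label{eq:family}
v_a=a+O(|a|^2),\qquad h_a=O(|a|^2).
\end{equation}
(If $\Sigma$ is nondegenerate, the family consists of $\Sigma$ alone.) Choose $a=a_i$ to minimize
\begin{equation}\label{eq:D}
D(a)=\Big(\eps^2+\|h_a\|_\infty^2+\int_U\dist(\cdot,\Sigma_a)^2\,e\Big)^{1/2},
\end{equation}
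and put $\delta=D(a)$, $h=h_a$. Then $\eps\leq\delta\leq D(0)\to0$. Any limit point $a_\infty$ of the $a_i$ has $\Sigma\subset\Sigma_{a_\infty}$, so $a_i\to0$. Since $\dim\cK<\infty$, we may assume that $h/\delta\to\hat h\in\cK$.

We use Fermi coordinates $(y,z)\in\Omega=\Sigma\times[-r,r]$ about $\Sigma_a$, where $r$ is fixed so small that $\Omega\subset U$ and $r|\nabla^2z|\leq\frac12$. In them $g=g_z+dz^2$ and $d\vol=\varrho\,dy\,dz$, where $dy$ is the area measure of $\Sigma$. These coefficients converge smoothly, $g_0$ to the metric of $\Sigma$ and $\varrho(\cdot,0)$ to $1$. Write
\[
\pi(y,z)=y,\qquad Z=\nabla z,\qquad P=\nabla u-u_zZ,\qquad \tau=|P|/|\nabla u|.
\]
With $\kappa=|\nabla^2z|^2+\Ric(Z,Z)$, the Riccati equation gives
\begin{equation}\label{eq:riccati}
\partial_z\Delta z=-\kappa,\qquad \partial_z\log\varrho=\Delta z=h-\kappa z+O(z^2).
\end{equation}
Since $\nabla_ZZ=0$,
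\begin{equation}\label{eq:commute}
\nabla u_z=\nabla_ZP+u_{zz}Z+\nabla_PZ,\qquad
2\nabla^2z(\nabla u_z,P)=\partial_z\big(\nabla^2z(P,P)\big)+O(|P|^2).
\end{equation}
Finally, \eqref{eq:ac} implies that the tensor $T=e\,g-\eps\,du\otimes du$ is divergence free. So for Lipschitz vector fields $X$,
\begin{equation}\label{eq:stationary}
\int_\Omega\langle T,\nabla X\rangle=0 .
\end{equation}

\subsection{Integral estimates}

\begin{lemm}\label{lemm:basic}
The following estimates hold.
\begin{enumerate}
\item[(a)] $\xi^-\leq C\eps(1-u^2)+C\exp(-c/\eps)$ on $U$, and $\int_U\xi^-\leq C\eps^2$.
\item[(b)] $\int_\Omega(|\xi|+\eps|P|^2)\leq C\delta^2$.
\item[(c)] If $|w|+|\nabla w|\leq C$, then $\int_\Omega w^2e\leq C\int_\cT w^2e+C\eps^2$.
\end{enumerate}
\end{lemm}

\begin{proof}
(a) Let $F(t)=W(t)+\Lambda\eps^2(1-t^2)$ with $2\Lambda>\sup_U|\Ric|$, and let $\Phi=\frac12\eps^2|\nabla u|^2-F(u)$. At a positive interior maximum of $\Phi$ we would have $\nabla u\neq0$ and $\eps^2\nabla^2u(\nu,\nu)=F'$. Bochner's formula would then give
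\[
0\geq\eps^2\Delta\Phi\geq F'(F'-W')+\eps^4\big(2\Lambda+\Ric(\nu,\nu)\big)|\nabla u|^2>0,
\]
because $F'(F'-W')=-2\Lambda\eps^2uW'+4\Lambda^2\eps^4u^2\geq0$. So $\Phi\leq C\exp(-c/\eps)$ by \eqref{eq:decay}, which is the pointwise bound. Testing \eqref{eq:ac} with $u$ gives $-\int_UuW'(u)\leq C\eps$. As $1-t^2\leq C(W(t)-tW'(t))$ on $[-1,1]$, we get $\int_U(1-u^2)\leq C\eps$, and the integral bound follows.

(b) By \eqref{eq:riccati} and the choice of $r$,
\begin{equation}\label{eq:zsquared}
\tfrac12\langle T,\nabla^2z^2\rangle=\xi+\eps|P|^2+z\big(e\Delta z-\eps\nabla^2z(P,P)\big)\geq\xi+\tfrac12\eps|P|^2-C(z^2+h^2)e.
\end{equation}
Integrate, and use \eqref{eq:stationary} and (a).

(c) Test \eqref{eq:ac} with $w^2W'(u)/\eps$ and apply Young's inequality:
\[
\int_\Omega w^2\Big(\eps W''|\nabla u|^2+\frac{(W')^2}{2\eps}\Big)\leq2\eps^3\int_\Omega|\nabla w|^2|\nabla u|^2\leq C\eps^2.
\]
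The bracket is at least $e$ off $\cT$, and at least $-Ce$ on $\cT$.
\end{proof}

The next lemma shows that the height cannot concentrate anywhere, even where the index does.

\begin{lemm}\label{lemm:compact}
Let $\psi=(\alpha+\beta z/\delta)^2$ with $\alpha,\beta\in\RR$ fixed. Then the functions $F(y)=\int_{-r}^r\psi e\,dz$ form a precompact sequence in $L^1(\Sigma)$. In particular they are equi-integrable, and $E(y)=\int_{-r}^re\,dz$ converges to $m\sigma$ in $L^1(\Sigma)$.
\end{lemm}

\begin{proof}
Extend a vector field $Y$ on $\Sigma$ independently of $z$, and put $X=\psi Y/\varrho$ in \eqref{eq:stationary}. We have $\divg X=\psi\varrho^{-1}\divg_\Sigma Y$ and $2\langle\nabla_{\nabla u}Y,\nabla u\rangle=(\mathcal L_Yg_z)(P,P)$. Hence
\[
\int_\Sigma F\divg_\Sigma Y=\int_\Sigma\langle A,\nabla Y\rangle+\langle B,Y\rangle,
\]
where $A$ and $B$ do not depend on $Y$, and
\[
|A|\leq C\int\psi\,\eps|P|^2\,dz,\qquad |B|\leq C\int\big(\psi e+\delta^{-1}\psi^{1/2}\eps|u_z||P|\big)\,dz .
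\]
Since $\int_\Omega\psi e\leq C$, Lemma \ref{lemm:basic}(b) and Cauchy--Schwarz bound $B$ in $L^1$. For fixed $\rho>0$, the region $|z|\leq\rho$ contributes at most $C(\delta^2+\rho^2)$ to $\|A\|_{L^1}$, and the rest contributes $o(1)$ by \eqref{eq:decay}. So $A\to0$ in $L^1$, and Lemma \ref{lemm:allard} applies. The limit of $E$ is identified by Theorem \ref{theo:background}(a).
\end{proof}

\subsection{The layers}

\begin{lemm}\label{lemm:layers}
There are sets $G=G_i\subset\Sigma$ with $|\Sigma\setminus G|\to0$ such that, uniformly for $y\in G$:
\begin{enumerate}
\item[(a)] $E(y)\to m\sigma$;
\item[(b)] if $(y,z)\in\cT$, then $t\mapsto u(y,z+\eps t)$ is $o(1)$-close in $C^1_{\mathrm{loc}}(\RR)$ to a translate of $\pm\HH$;
\item[(c)] $\cT\cap\pi^{-1}(y)$ consists of exactly $m$ intervals, the \emph{layers}. Each has length $O(\eps)$, is mapped bijectively onto $[-b,b]$ by $u$, and has $\tau<\frac14$ on it.
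\end{enumerate}
Consequently, $u$ has the same sign at $z=r$ and $z=-r$ if and only if $m$ is even. Also,
\begin{equation}\label{eq:separation}
\delta/\eps\to\infty\quad\text{if }m\geq2.
\end{equation}
\end{lemm}

\begin{proof}
By the last two lemmas, $|E-m\sigma|+\int(|\xi|+\eps|P|^2)\,dz$ tends to zero in $L^1(\Sigma)$. So it tends to zero uniformly on sets $G'$ with $|\Sigma\setminus G'|\to0$.

Let $y\in G'$ and $(y,z)\in\cT$. The functions $v(t)=u(y,z+\eps t)$ are bounded in $C^2$, and $\int|W(v)-\frac12(v')^2|\,dt\to0$. Any $C^1_{\mathrm{loc}}$ limit thus satisfies $|v'|=q(v)$ and $|v(0)|\leq b$, so it is a translate of $\pm\HH$. Also $\eps|P|$ is uniformly Lipschitz in $t$ and tends to zero in $L^2(dt)$, hence uniformly. This proves (a)--(c) on $G'$, with some number $N(y)$ of layers in place of $m$.

By (b), the distances between layers are much larger than $\eps$, and $E\geq(\sigma-o(1))N$. So $N\leq m$. To get equality on most of $G'$, take $\gamma\in C_c^\infty(-b,b)$ with $\int\gamma q=\sigma$. The function $\beta(t)=q(t)^{-1}\int_{-1}^t(\gamma-1)q$ is smooth on $[-1,1]$ and vanishes at $\pm1$. Testing \eqref{eq:ac} with $\beta(u)/\eps$ gives
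\[
0=\int_\Omega\beta'(e-\xi)+\frac{\beta q'}q(e+\xi)=\int_\Omega(\gamma(u)-1)e+o(1).
\]
On $G'$ we have $\int\gamma(u)e\,dz=\sigma N+o(1)$. Since $E$ is equi-integrable, it follows that $\int_{G'}N\to m|\Sigma|$. We may therefore take $G=G'\cap\{N=m\}$.

The claim about signs follows from (c). If $m\geq2$, then over each $y\in G$ some layer has $|z|/\eps\to\infty$, uniformly in $y$. It carries energy at least $c$, which gives \eqref{eq:separation}.
\end{proof}

For $y\in G$, let $f_1(y)<\dots<f_m(y)$ be heights chosen measurably, one in each layer. The choice matters only up to $O(\eps)$.

\begin{prop}[The layers do not collapse]\label{prop:collapse}
Suppose that $\delta/\eps\to\infty$, and that each $f_j/\delta$ converges in measure to a distributional solution $\varphi_j\in L^1(\Sigma)$ of $J\varphi_j=\hat h$. Then $\varphi_m-\varphi_1$ is a smooth positive Jacobi field. In particular $m\geq2$.
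\end{prop}

\begin{proof}
The function $\hat h$ lies in both the kernel and the range of $J$, so $\hat h=0$ and $\varphi_j\in\cK$. By the strong maximum principle, $\varphi_m-\varphi_1\geq0$ is positive unless all $\varphi_j$ equal a single $\varphi\in\cK$. Suppose that they do, and let $w=z-\delta\varphi(y)$.

Over a subset of $G$ whose complement in $\Sigma$ has measure $o(1)$, we have $w=o(\delta)$ uniformly on $\cT$. Over the complement, $\int w^2e\leq C\int(z^2+\delta^2)e=o(\delta^2)$ by Lemma \ref{lemm:compact}. So Lemma \ref{lemm:basic}(c) gives $\int_\Omega w^2e=o(\delta^2)$.

Put $a'=a+\delta\varphi$. By \eqref{eq:family}, smooth dependence, and $a\to0$, the hypersurface $\Sigma_{a'}$ is a graph $z=\delta\varphi(y)+o(\delta)$, and $h_{a'}=h+o(\delta)=o(\delta)$. Thus $\dist(\cdot,\Sigma_{a'})\leq|w|+o(\delta)$ on $\Omega$. The energy in $U\setminus\Omega$ is exponentially small, so $D(a')=o(\delta)$. This contradicts the choice of $a$.
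\end{proof}

\section{Integral estimates for stable phase transitions}\label{sec:stable}

We keep the setting of Section \ref{subsec:setup}. Let $B'\Subset B\subset\Omega$ be fixed balls, and assume that $u$ is stable in $B$. Put
\[
\cR=B'\cap\{|u|\leq\tfrac12,\ \nabla u\neq0\},\qquad L=\Delta-\eps^{-2}W''(u).
\]
Differentiating \eqref{eq:ac} gives $L\nabla u=\Ric(\nabla u)$. If $X$ is a smooth function or vector field and $\zeta\in C_c^\infty(B)$, then $Q(\zeta|X|)\geq0$. After an integration by parts this reads
\begin{equation}\label{eq:stability}
\int\zeta^2\big(|\nabla X|^2-|\nabla|X||^2+\langle X,LX\rangle\big)\leq\int|X|^2|\nabla\zeta|^2.
\end{equation}
We fix $\zeta$ equal to $1$ near $\overline{B'}$, and take $X=\nabla u$, $q(u)$ and $P$ in turn.

\subsection{Mean curvature}

\begin{prop}\label{prop:H}
$\displaystyle\int_\cR|H||\nabla u|\leq C\eps$.
\end{prop}

\begin{proof}
In this proof only, we use the metric $\eps^{-2}g$ and integrate against $\eps^{n-1}$ times its volume measure. Then $\Delta u=W'(u)$, all derivatives of $u$ are bounded, and $|\Ric|+|\nabla\zeta|^2+|\nabla^2\zeta|\leq C\eps^2$. We now write $e=W+\frac12|\nabla u|^2$ and $\xi=W-\frac12|\nabla u|^2$. Their integrals are unchanged, so $\int e\leq C$ and $\int\xi^-\leq C\eps^2$. The claim becomes $\int_\cR|H||\nabla u|\leq C\eps^2$.

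\emph{Step 1: two stability inequalities.} Let $\cB^2=|\nabla^2u|^2-|\nabla|\nabla u||^2$. Since $Lq(u)=-2q''\xi$, the choices $X=\nabla u$ and $X=q(u)$ in \eqref{eq:stability} give
\begin{equation}\label{eq:two.tests}
\int\zeta^2\cB^2\leq C\eps^2,\qquad-\int\zeta^2qq''\xi\leq C\eps^2.
\end{equation}

\emph{Step 2: an equation for $\xi$.} Where $\nabla u\neq0$, the quantity $\cB=|\nabla u||\nabla\nu|$ bounds every component of $\nabla^2u$ in a frame adapted to $\nu$, except $\nabla^2u(\nu,\nu)=W'-H|\nabla u|$. In particular $|H||\nabla u|\leq C\cB$. Bochner's formula and the definition of $\xi$ give
\begin{align}
\Delta\xi&=(\Delta u)^2-|\nabla^2u|^2-\Ric(\nabla u,\nabla u)=2qq'H|\nabla u|+O(\cB^2+\eps^2e),\notag\\
\langle\nabla u,\nabla\xi\rangle&=H|\nabla u|^3=(q^2-2\xi)H|\nabla u|.\label{eq:H.xi}
\end{align}
Therefore
\begin{equation}\label{eq:xi}
R:=q\Delta\xi-2q'\langle\nabla u,\nabla\xi\rangle\quad\text{satisfies}\quad|R|\leq C(\xi^2+\cB^2+\eps^2e).
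\end{equation}
This also holds almost everywhere on $\{\nabla u=0\}$, since $\nabla^2u=0$ almost everywhere there.

We next prove that
\begin{equation}\label{eq:weighted}
\int\zeta^2(q|\xi|+\xi^2)\leq C\eps^2.
\end{equation}
For $W=\frac14(1-t^2)^2$ we have $q''=-\sqrt2$, and this follows at once from \eqref{eq:two.tests} and $\xi\leq\frac12q^2$. Steps 3 and 4 are needed only for general $W$.

\emph{Step 3: changing the weight.} Define
\[
\beta(t)=\frac{\sqrt2\,t+q'(t)}{q(t)},\qquad\gamma(t)=\frac1{q(t)^3}\int_{-1}^tq^2\beta .
\]
The function $\beta$ is odd and smooth on $[-1,1]$. So the integral vanishes to third order at both endpoints, and $\gamma$ is smooth on $[-1,1]$ too. We have $(q\gamma)'+2q'\gamma=\beta$ and $\divg(\beta(u)\nabla u)=\sqrt2\,q+qq''-2\beta'\xi$. Integration by parts thus gives
\[
\int\zeta^2\gamma(u)R=\int\zeta^2\xi\big(\sqrt2\,q+qq''-2\beta'\xi\big)+O\Big(\int|\xi|\big(|\nabla u||\nabla\zeta^2|+|\Delta\zeta^2|\big)\Big).
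\]
The last term is $O(\int\zeta^2\xi^2+\eps^2)$. By \eqref{eq:two.tests}, \eqref{eq:xi} and the bound on $\xi^-$,
\begin{equation}\label{eq:absorb}
\int\zeta^2q|\xi|\leq C_1\int\zeta^2\xi^2+C\eps^2.
\end{equation}

\emph{Step 4: absorbing $\xi^2$.} Let $\theta=1/(2C_1)$. Since $\xi\leq q^2$,
\begin{equation}\label{eq:split}
\xi^2\leq\theta q|\xi|+C\xi^-+C\mathbf 1_{\{\xi>\theta^2\}}.
\end{equation}
We claim that, for large $i$, the average of $\cB^2$ over $B_1(x)$ is at least $c$ whenever $x\in\spt\zeta$ and $\xi(x)>\theta^2$.

Otherwise we obtain in the limit a stable solution $v$ on $\RR^n$ with $\xi(0)\geq\theta^2$, whose normal $\nu$ is locally constant on $B_1\cap\{\nabla v\neq0\}$. Then the derivatives of $v$ in $n-1$ independent directions vanish on an open set. They solve the linearized equation, so they vanish everywhere by unique continuation. Thus $v$ depends on one variable, and $W(v)-\frac12(v')^2$ is a positive constant. So either $v\equiv0$, or $v$ is periodic and nonconstant. Both are unstable on $\RR$: the first because $W''(0)<0$, the second because $v'$ solves the linearized equation and has infinitely many zeros. A wide cutoff in the other variables shows that they are unstable on $\RR^n$. This proves the claim.

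By the claim, a covering argument, and \eqref{eq:two.tests} with a larger cutoff, the set $\spt\zeta\cap\{\xi>\theta^2\}$ has measure at most $C\eps^2$. Now \eqref{eq:absorb} and \eqref{eq:split} give \eqref{eq:weighted}.

\emph{Step 5: conclusion.} We now know that $\int\zeta^2(q|\xi|+|R|)\leq C\eps^2$. Fix $\rho>0$ so that $|u|\leq\frac34$ on $B_{2\rho}(x)$ whenever $x\in\cR$. On such a ball, \eqref{eq:xi} is a uniformly elliptic linear equation for $\xi$ with uniformly smooth coefficients. The gradient of its Green's function is integrable, so the usual interior estimate holds:
\[
\int_{B_\rho(x)}|\nabla\xi|\leq C\int_{B_{2\rho}(x)}(|\xi|+|R|).
\]
Summing over a cover with bounded overlap gives $\int_\cR(|\nabla\xi|+|\xi|)\leq C\eps^2$. Finally $H|\nabla u|$ is bounded, so \eqref{eq:H.xi} shows that $|H||\nabla u|\leq C(|\nabla\xi|+|\xi|)$ on $\cR$.
\end{proof}

\subsection{The steep region}

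\begin{prop}\label{prop:steep}
Let $\cR'=\cR\cap\{\tau\geq\frac14\}$. Then $\displaystyle\int_{\cR'}(1+|\sff|)|\nabla u|\leq C(\eps+\delta^{3/2})$.
\end{prop}

\begin{proof}
From $P=\nabla u-u_zZ$, $P\perp Z$ and \eqref{eq:commute} we get
\[
\langle P,LP\rangle=-2\nabla^2z(\nabla u_z,P)+O(|P||\nabla u|)=-\partial_z\big(\nabla^2z(P,P)\big)+O(|P||\nabla u|).
\]
Take $X=P$ in \eqref{eq:stability} and integrate the $z$-derivative by parts. With $\omega=P/|P|$, Lemma \ref{lemm:basic}(b) yields
\begin{equation}\label{eq:horizontal}
\int_{B'\cap\{P\neq0\}}\eps|P|^2|\nabla\omega|^2\leq C\int_\Omega\eps|P||\nabla u|\leq C\delta .
\end{equation}
If $X,Y$ are unit vectors and $Y\perp\omega,Z$, then $\nabla^2u(X,Y)=|P|\langle\nabla_X\omega,Y\rangle+u_z\nabla^2z(X,Y)$. Such $Y$ span a hyperplane in the tangent space of the level set. So this identity controls all entries of $\sff$ but one diagonal entry, which is determined by $H$ and the others. Hence
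\[
|\sff||\nabla u|\leq C\big(|H||\nabla u|+|P||\nabla\omega|+|\nabla u|\big).
\]
On $\cR'$ we have $c/\eps\leq W/\eps\leq|\xi|+8\eps|P|^2$, so $\vol(\cR')\leq C\eps\delta^2$. Thus $\int_{\cR'}|\nabla u|\leq C\delta^2$. By \eqref{eq:horizontal} and Cauchy--Schwarz, $\int_{\cR'}|P||\nabla\omega|\leq C\delta^{3/2}$. Proposition \ref{prop:H} bounds the remaining term.
\end{proof}

\section{Bounded Morse index and Jacobi fields}\label{sec:bounded}

\begin{prop}\label{prop:jacobi}
In the setting of Section \ref{subsec:setup}, let $m\geq2$. Suppose that, outside a finite set $S\subset\Sigma$, every point of $\Sigma$ has a neighborhood in $U$ on which $u_i$ is stable for all large $i$. Then $\Sigma$ has a smooth positive Jacobi field.
\end{prop}

\begin{proof}
By \eqref{eq:separation}, $\eps=o(\delta)$. We verify the other hypothesis of Proposition \ref{prop:collapse}.

\emph{Step 1: choosing a level set.} On $\cT$ we have $|\nabla u|\leq Ce$ and $\tau^2e\leq\eps|P|^2+|\xi|$, so $\int_\cT(z^2+\tau^2)|\nabla u|\leq C\delta^2$. The part of $\cT$ over a compact set $K\subset\Sigma\setminus S$ is covered by finitely many balls $B'$ as in Section \ref{sec:stable}. So the integrals in Propositions \ref{prop:H} and \ref{prop:steep}, taken over $K$, are $o(\delta)$. This remains true for compact sets $K=K_i$ which exhaust $\Sigma\setminus S$ slowly enough.

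By the coarea formula and Sard's theorem, there is a regular value $t_i\in(-\frac12,\frac12)$ such that the closed hypersurface $\Gamma=\Omega\cap\{u=t_i\}$ satisfies
\begin{equation}\label{eq:level}
\int_\Gamma(z^2+\tau^2)\leq C\delta^2,\qquad
\int_{\Gamma\cap\pi^{-1}(K)}\Big(|H|+\mathbf 1_{\{\tau\geq1/4\}}(1+|\sff|)\Big)=o(\delta).
\end{equation}
On $\Gamma$ we have $\tau=|\nabla^\Gamma z|$, so $|\nabla^\Gamma\tau|\leq C(1+|\sff|)$. The map $\pi|_\Gamma$ is a local diffeomorphism where $\tau<1$.

\emph{Step 2: cutting out graphs.} Fix $0\leq\chi\in C_c^\infty(\frac14,\frac34)$ with $\chi(\frac12)=1$, and set
\[
k(y)=\sum_{x\in\Gamma\cap\pi^{-1}(y)}\chi(\tau(x)).
\]
This function is smooth on $\Sigma$, and $\int_K|\nabla k|=o(\delta)$ by the area formula and \eqref{eq:level}. No point of $\Gamma$ over $\{k<1\}$ has $\tau=\frac12$. Hence $\Gamma\cap\{\tau<\frac12\}$ is a finite covering over each component of $\{k<1\}$.

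Let $\cO$ be the union of the components over which this covering has exactly $m$ sheets. Ordered by height, the sheets are the graphs of smooth functions $f_1<\dots<f_m$ on $\cO$. They satisfy $\sup|f_j|\to0$, $|\nabla f_j|\leq C$, and
\begin{equation}\label{eq:energy}
\int_\cO(f_j^2+|\nabla f_j|^2)\leq C\delta^2.
\end{equation}
Let $\eta=\max\{1-2k,0\}$ on $\cO$ and $\eta=0$ elsewhere. Then $\eta$ is Lipschitz, has compact support in $\cO$, and satisfies $\int_K|\nabla\eta|=o(\delta)$. By Lemma \ref{lemm:layers}(c), on $G$ we have $\eta=1$, and $f_j$ lies in the $j$-th layer.

\emph{Step 3: the limit.} The functions $\eta f_j/\delta$ are bounded in $L^2(\Sigma)$. In the identity
\[
\nabla(\eta f_j/\delta)=\eta\nabla f_j/\delta+f_j\nabla\eta/\delta,
\]
the first term is bounded in $L^2(\Sigma)$, and the second tends to zero in $L^1_{\mathrm{loc}}(\Sigma\setminus S)$. By Rellich's theorem, $\eta f_j/\delta\to\varphi_j$ in $L^1(\Sigma)$ and $\eta\nabla f_j/\delta\rightharpoonup\nabla\varphi_j$ in $L^2$, for some $\varphi_j\in W^{1,2}(\Sigma\setminus S)$. In particular $f_j/\delta\to\varphi_j$ in measure.

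The area integrand for graphs is $\mathfrak a(y,z,p)=\varrho\,(1+|p|_{g_z}^2)^{1/2}$. By \eqref{eq:riccati}, for $z=o(1)$ and $|p|\leq C$,
\[
\partial_p\mathfrak a=p+o(1)|p|+O(|p|^2),\qquad
\partial_z\mathfrak a=h-\kappa_\Sigma z+o(1)(|h|+|z|)+O(|p|^2).
\]
Let $\psi\in C_c^\infty(\Sigma\setminus S)$. The first variation of the area of the graph of $f_j$ in the direction $\eta\psi$ has size at most $C\int_{\Gamma\cap\pi^{-1}(K)}|H|=o(\delta)$. In this first variation the term containing $\nabla\eta$ is $o(\delta)$, since $\partial_p\mathfrak a$ is bounded. The errors in the expansions above contribute $o(\delta)$, by \eqref{eq:energy}. Thus
\[
\int_\Sigma\eta\big(\langle\nabla f_j,\nabla\psi\rangle+(h-\kappa_\Sigma f_j)\psi\big)=o(\delta).
\]
Dividing by $\delta$, we find that $J\varphi_j=\hat h$ weakly on $\Sigma\setminus S$.

Since $\dim\Sigma\geq2$, finite sets have zero capacity. So $\varphi_j\in W^{1,2}(\Sigma)$, and $C_c^\infty(\Sigma\setminus S)$ is dense in $W^{1,2}(\Sigma)$. The equation therefore holds on all of $\Sigma$, and Proposition \ref{prop:collapse} applies.
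\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Fix a countable base of balls in $M\setminus\partial M$. After a diagonal argument, on each of them $u_i$ is either stable for all large $i$ or unstable for all large $i$. Let $S$ be the set of points lying in no ball of the first kind. Any $I_0+1$ points of $S$ would lie in disjoint balls of the second kind, contradicting $\ind(u_i)\leq I_0$. So $S$ is finite.

If $\Sigma$ is two-sided and $m\geq2$, Proposition \ref{prop:jacobi} gives a positive Jacobi field. A positive eigenfunction belongs to the lowest eigenvalue, so $\Sigma$ is stable.

If $\Sigma$ is one-sided, lift $u_i$ to the double cover of a tubular neighborhood in which $\Sigma$ lifts to its connected two-sided double cover $\widetilde\Sigma$. The lifts converge to $m|\widetilde\Sigma|$, and they are locally stable off the preimage of $S$. The boundary of the tubular neighborhood of $\Sigma$ is connected, so the lifts have the same sign on both sides of $\widetilde\Sigma$. By Lemma \ref{lemm:layers}, $m$ is even. Hence Proposition \ref{prop:jacobi} applies to $\widetilde\Sigma$.

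Finally, a bumpy metric admits no nonzero Jacobi field. If $\Ric>0$, no closed two-sided minimal hypersurface is stable, as one sees by testing with a constant.
\end{proof}

\section{The index of multiplicity one limits}\label{sec:one}

We now prove Theorem \ref{theo:index}. The parity argument just given does not use stability, so $\Sigma$ is two-sided. We apply Section \ref{sec:heights} near each component, with $m=1$. It suffices to prove the theorem along a subsequence of any given subsequence.

\subsection{The transition region has height $O(\eps)$}

\begin{lemm}\label{lemm:delta}
If $m=1$, then $\delta\leq C\eps$.
\end{lemm}

\begin{proof}
Suppose that $\delta/\eps\to\infty$. By Lemma \ref{lemm:compact} and polarization, $(\sigma\delta)^{-1}\int ze\,dz$ converges in $L^1(\Sigma)$ to some $\varphi$. By Lemma \ref{lemm:layers}, on fibers over $G$ the energy in $\{|z-f_1|\geq\sqrt{\eps\delta}\}$ tends to zero, and $f_1^2\leq C\int z^2e\,dz+C\eps^2$. Cauchy--Schwarz gives $\int_G|\int(z-f_1)e\,dz|\,dy=o(\delta)$. So $f_1/\delta\to\varphi$ in measure.

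For $\psi\in C^\infty(\Sigma)$, take $X=\psi Z-z\nabla\psi$ in \eqref{eq:stationary}. As $T$ is symmetric and $\nabla^2\psi(Z,Z)=0$,
\[
\int_\Omega e\,(\psi\Delta z-z\Delta\psi)=O\Big(\int_\Omega\eps|P|^2+\eps|z||P||\nabla u|\Big)=O(\delta^2).
\]
Divide by $\sigma\delta$ and use \eqref{eq:riccati} to get $J\varphi=\hat h$. This contradicts Proposition \ref{prop:collapse}.
\end{proof}

The next proof follows the mean value inequality for stationary varifolds \cite{All72}.

\begin{lemm}\label{lemm:sup}
If $m=1$, then $\ell:=\max_\cT|z|\leq C\eps$.
\end{lemm}

\begin{proof}
We may assume that $\ell\geq2\eps$. Let $d$ be the distance from a point of $\cT$ with $|z|=\ell$. Since $e\geq c/\eps$ where $d<c\eps$, we have $\eps^{1-n}\int_{\{d<\eps\}}z^2e\geq c\ell^2$.

Let $k(s)=\max\{s,\eps\}^{1-n}\chi(s)$, where $\chi$ is a fixed nonincreasing cutoff, equal to $1$ near $0$, with small support. Put $\Phi=\int_d^\infty sk(s)\,ds$, so that $0\leq\Phi\leq Cd^{2-n}$. We have $\nabla^2(d^2/2)=g+O(d^2)$, $\operatorname{tr}T=(n-1)e+\xi$, and $T(\nabla d,\nabla d)\leq e$. Therefore
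\begin{align*}
\langle T,\nabla^2\Phi\rangle&\leq-\big((n-1)k(d)+d\,k'(d)\big)e+k(d)\xi^-+Cd^2k(d)e\\
&\leq-\eps^{1-n}\mathbf 1_{\{d<\eps\}}e+d^{1-n}\xi^-+Cd^{2-n}e.
\end{align*}
Take $X=z^2\nabla\Phi-\Phi\nabla z^2$ in \eqref{eq:stationary}. Using \eqref{eq:zsquared} and $|h|\leq C\eps$, we obtain
\[
c\ell^2\leq\int_\Omega d^{2-n}(z^2+\eps^2)e+\int_\Omega(d^{2-n}+d^{1-n}z^2)\xi^-.
\]
By \eqref{eq:decay} and Lemma \ref{lemm:basic}(a), $\eps e+\eps^{-1}\xi^-\leq C\exp(-c\max\{|z|-\ell,0\}/\eps)$. On each slice $\{z=\text{const}\}$, the integral of $d^{2-n}$ over $\{d<\rho\}$ is at most $C\rho$. So the second integral is at most $C\eps\ell$.

In the first integral, the region $\{d\geq\rho\}$ contributes at most $C\rho^{2-n}\eps^2$, by Lemma \ref{lemm:delta}. The region $\{d<\rho\}$ contributes at most $C\rho\ell^2$. For this, use the density bound of Theorem \ref{theo:background}(a) where $|z|\leq\ell$, and the exponential bound elsewhere. Fixing $\rho$ small gives $\ell^2\leq C\eps^2+C\eps\ell$.
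\end{proof}

By \cite[Theorem 1]{BHM}, a solution $v:\RR^n\to[-1,1]$ of $\Delta v=W'(v)$ which tends to $\pm1$ uniformly as $x_n\to\pm\infty$ is a translate of $\HH(x_n)$. Up to sign, this applies to every blow-up of $u$ at scale $\eps$ about points $(y,0)$, by Lemmas \ref{lemm:layers} and \ref{lemm:sup} and by \eqref{eq:decay}. Hence, uniformly in $y\in\Sigma$,
\begin{equation}\label{eq:fibers}
\eps|\nabla u|\leq C\exp(-c|z|/\eps),\qquad\int\eps u_z^2\,dz\to\sigma,\qquad\int(\eps|P|^2+\eps^3|\nabla P|^2)\,dz\to0.
\end{equation}

\subsection{Comparing the second variations}

We split test functions along the fibers, as in \cite{dPKW} and \cite[Section 5]{CM}. We use $u_z$ in place of the derivative of a model profile, so no expansion of $u$ to order $\eps^2$ is needed.

\begin{proof}[Proof of Theorem \ref{theo:index}]
Let $p$ be $u_z$ cut off near $z=\pm r$. The cutoff causes only exponentially small errors. For $\psi\in C^\infty(M)$, write on $\Omega$
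\[
\psi=f(y)p+w,\qquad\int_{-r}^rwp\,dz=0\quad\text{for all }y.
\]
Put $\|f\|^2=\int_\Sigma|\nabla f|^2+f^2$ and $\|w\|^2=\int_\Omega\eps|\nabla w|^2+\eps^{-1}w^2$. Let $Q_\Omega$ be $Q$ with the integral restricted to $\Omega$, and let $Q_\Sigma(f)=-\int_\Sigma fJf$.

First, $Q_\Omega(w)\geq c\|w\|^2$. It is enough to prove this on each fiber, keeping only $z$-derivatives. If it failed, rescaled and normalized counterexamples would converge weakly to a function orthogonal to $\HH'$ on which the form of $-\partial_t^2+W''(\HH)$ is nonpositive. This operator is nonnegative with kernel $\RR\HH'$, so the limit is zero. The counterexamples then tend to zero in $L^2_{\mathrm{loc}}$. This is impossible, since $W''(u)\geq1$ for $|z|\geq C\eps$.

Second, Bochner's formula and \eqref{eq:riccati} give
\[
Lu_z=\langle\nabla u,\nabla\Delta z\rangle+2\Ric(\nabla u,Z)+2\langle\nabla^2u,\nabla^2z\rangle
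=\kappa u_z+2\langle\nabla P,\nabla^2z\rangle+O(|P|).
\]
Integrate by parts, use \eqref{eq:commute}, and integrate by parts again in $z$. With \eqref{eq:fibers}, this gives
\[
\Big|\eps\int_\Omega f^2p\langle\nabla P,\nabla^2z\rangle\Big|\leq C\eps\int_\Omega(f^2+|f||\nabla f|)|\nabla u||P|=o(1)\|f\|^2.
\]
Hence
\[
Q_\Omega(fp)=\eps\int_\Omega\big(p^2|\nabla f|^2-f^2pLp\big)=\sigma Q_\Sigma(f)+o(1)\|f\|^2.
\]

Third, the mixed term is
\[
Q_\Omega(fp,w)=\eps\int_\Omega\big(p\langle\nabla f,\nabla w\rangle-w\langle\nabla f,\nabla p\rangle-fwLp\big).
\]
By \eqref{eq:commute} and \eqref{eq:fibers}, $\int\eps^3(|\nabla_yp|^2+|Lp|^2)\,dz\to0$ uniformly. So the last two terms are $o(1)\|f\|\|w\|$. In the first term we may freeze $g_z$ and $\varrho$ at $z=0$, with error $O(\eps)\|f\|\|w\|$. Since $\int p\nabla_yw\,dz=-\int w\nabla_yp\,dz$, this term is $o(1)\|f\|\|w\|$ as well.

Altogether, $Q_\Omega(\psi)\geq\sigma Q_\Sigma(f)-o(1)\|f\|^2+c\|w\|^2$. Require $f$, on each component of $\Sigma$, to be orthogonal to the eigenfunctions of $-J$ with nonpositive eigenvalue. These are $\ind(\Sigma)+\nul(\Sigma)$ linear conditions on $\psi$, and they imply $Q_\Sigma(f)\geq c\|f\|^2$. Outside the sets $\Omega$ we have $W''(u)\geq1$. So $Q$ is positive definite on a subspace of codimension at most $\ind(\Sigma)+\nul(\Sigma)$.
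\end{proof}

\section{Application to min-max}\label{sec:applications}

The two theorems give the following known result, due to \cite{CM} for $n=3$ and to \cite{FSS,L2} in higher dimensions. The deduction is the one in \cite[Section 6]{CM}.

\begin{coro}
Let $(M^n,g)$, $3\leq n\leq7$, be closed and bumpy. For each $p\geq1$ there is a closed, embedded, two-sided minimal hypersurface of index $p$ with area between $C^{-1}p^{1/n}$ and $Cp^{1/n}$, where $C$ does not depend on $p$.
\end{coro}

\begin{proof}
For small $\eps$, Gaspar--Guaraco \cite{GG} construct solutions with energy comparable to $p^{1/n}$ and $\ind(u)\leq p\leq\ind(u)+\nul(u)$. By Theorems \ref{theo:background} and \ref{theo:main}, a subsequence converges with multiplicity one to a two-sided $\Sigma$. Upper bounds on the index pass to two-sided limits \cite{Hie}, so $\ind(\Sigma)\leq p$. Since $\nul(\Sigma)=0$, Theorem \ref{theo:index} gives $\ind(\Sigma)\geq p$.
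\end{proof}

\appendix

\section{A compactness lemma}\label{app}

This is a form of Allard's strong constancy lemma \cite{All86}. The proof follows De~Philippis--De~Rosa--Ghiraldin \cite{DDG}.

\begin{lemm}\label{lemm:allard}
Let $F_i\geq0$ be smooth functions on a closed connected manifold $\Sigma$, bounded in $L^1$. Suppose that
$\int F_i\divg Y=\int\langle A_i,\nabla Y\rangle+\langle B_i,Y\rangle$
for all smooth vector fields $Y$, where $A_i$ and $B_i$ are smooth, $\|A_i\|_{L^1}\to0$, and $\|B_i\|_{L^1}\leq C$. Then $(F_i)$ is precompact in $L^1$.
\end{lemm}

\begin{proof}
Let $\overline F_i$ be the mean of $F_i$. Taking $Y$ to be a gradient shows that
\[
F_i=\big(\overline F_i-\Delta^{-1}\divg B_i\big)+\Delta^{-1}\divg\divg A_i .
\]
The operator $\Delta^{-1}\divg$ has order $-1$, so it is compact on $L^1$. Along a subsequence, the bracket thus converges in $L^1$ to some $F$, and $\int F_i\to\int F$. The operator $\Delta^{-1}\divg\divg$ has order zero, so it satisfies the Calder\'on--Zygmund weak $(1,1)$ inequality. Hence the last term tends to zero in measure, and $F_i\to F$ in measure. As $F_i\geq0$ and the integrals converge, Scheff\'e's lemma gives convergence in $L^1$.
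\end{proof}

\end{document}
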